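\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Free}{Free}

\begin{document}

\title[Kervaire classes at higher heights]{Kervaire classes at higher heights: The Mahowald--Ravenel--Shick conjecture for the localized Adams spectral sequence computing $\pi_*(v_n^{-1}y(n))$}
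\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mahowald, Ravenel, and Shick conjectured a description of the homotopy groups of the telescope $v_n^{-1}y(n)$. It has two parts: a pattern of Adams differentials truncating the higher Kervaire classes $b_{i,j}$, and the absence of further differentials. At every odd prime, we prove the first part for all $n$ and disprove the second for $n=2$ and for all $n\geq 4$.
\end{abstract}
\maketitle

\section*{Introduction}

Let $p$ be an odd prime. The odd-primary Kervaire invariant problem concerns the classes $b_j$ on the Adams $2$-line, which are the $p$-fold Massey products of $h_j=[\xi_1^{p^j}]$. Toda \cite{Toda} found the first differential on them, which leads to the relations $\alpha_1\beta_1^p=0$ and $\beta_1^{p^2+1}=0$. Ravenel \cite{Rav78} proved that only $b_0$ survives when $p\geq5$. For $p=3$, Belmont and Ray \cite{BR} developed an approach through Lubin--Tate theory proposed by Hill, Hopkins, and Ravenel, and a solution has since been announced in \cite{OAI}.

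The $b_j$ form the first row of a doubly indexed family $b_{i,j}$, attached in the same way to $h_{i,j}=[\xi_i^{p^j}]$. The later rows are expected to account for the part of $v_n$-periodic homotopy that Lubin--Tate theory does not see. The standard place to study them is Mahowald's Thom spectrum $y(n)$, a ring spectrum with
$$H_*(y(n);\F_p)\cong\Lambda[\tau_0,\dots,\tau_{n-1}]\otimes\F_p[\xi_1,\dots,\xi_n].$$
The homotopy of its telescope $Y(n)=v_n^{-1}y(n)$ is computed by a localized Adams spectral sequence with
\begin{equation}\label{eq:E2}
E_2=R(n)_*\otimes\Lambda[h_{n+i,j}]\otimes\F_p[b_{n+i,j}]\qquad(i\geq1,\ 0\leq j\leq n-1),
\end{equation}
where $R(n)_*=\F_p[v_n^{\pm1},v_{n+1},\dots,v_{2n}]$.

\begin{conjecture}[Mahowald--Ravenel--Shick \cite{MRS}]\label{conj}
In this spectral sequence the following hold.
\begin{enumerate}
\item (Differentials) For $i\geq1$ and $0\leq r\leq n-1$, the class $h_{2n+i-r,r}$ survives to $E_{2p^r}$, and up to a unit in $\F_p$,
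$$d_{2p^r}(h_{2n+i-r,r})=v_n\,b_{n+i,n-1-r}^{p^r}.$$
The classes $b_{n+i,j}$ with $j\leq n-2$ survive to $E_{2p^{n-1}+1}$.
\item (Collapse) $E_{2p^{n-1}+1}=E_\infty$.
\end{enumerate}
\end{conjecture}

For $n=1$ this is the pattern in Miller's proof of the height one telescope conjecture \cite{Miller}. For $n\geq2$ it was designed to disprove the telescope conjecture, and \cite{MRS} gives evidence for (1) from a Thomified Eilenberg--Moore spectral sequence. Burklund, Hahn, Levy, and Schlank \cite{BHLS} eventually disproved the telescope conjecture using algebraic $K$-theory, by an argument that does not address either part of Conjecture \ref{conj}. The conjecture has remained the working model for telescopic homotopy groups. See \cite{BBBCX} for a $2$-primary version, and \cite{Burklund}, where conjectures of this form are the hypotheses of a lower bound on the size of the stable stems.

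Our first result is that the predicted differentials occur.

\begin{theorem}\label{thm:A}
Conjecture \ref{conj}(1) holds for all odd $p$ and all $n\geq1$. Moreover,
$$E_{2p^{n-1}+1}=E_{p^n+1}=R(n)_*\otimes\Lambda[h_{n+i,j}:i+j\leq n]\otimes\bigotimes_{\substack{i\geq1\\0\leq j\leq n-2}}\F_p[b_{n+i,j}]\big/\big(b_{n+i,j}^{p^{n-1-j}}\big).$$
\end{theorem}

\begin{corollary}\label{cor:growth}
The image of $\pi_Ny(n)\to\pi_NY(n)$ has dimension $O(N^{n(n+1)/2})$.
\end{corollary}

The $E_2$ page alone gives no polynomial bound. Our second result is that the spectral sequence does not stop there.

\begin{theorem}\label{thm:B}
Conjecture \ref{conj}(2) is false for all odd $p$ when $n=2$ or $n\geq4$. The following classes are nonzero permanent cycles on $E_{p^n+1}$, and each is hit by a later differential:
\begin{enumerate}
\item $h_{3,0}b_{3,0}$, if $n=2$;
\item $b_{n+1,0}^{p^2+1}$, if $n\geq4$.
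\end{enumerate}
\end{theorem}

So the nilpotence order of the first Kervaire class of $Y(n)$ is bounded independently of $n$, by the exponent in Toda's relation for $\beta_1$. The conjecture predicted order $p^{n-1}$. We do not settle the collapse question for $n=3$, and we do not determine $E_\infty$ for any $n\geq2$.

Following \cite{MRS}, we compare $y(n)$ with $\Omega^3S^{2p^n+1}$. The difficulty in Theorem \ref{thm:A} is that inverting $v_n$ creates classes of very negative filtration, so degree arguments cannot exclude short differentials. We dualize the triple loop space to a bar construction and work before inverting $v_n$. There, the differentials of bounded length on an entire divided power family are controlled by finitely many obstructions to a map of $\E_1$-rings. The obstruction theory is of Goerss--Hopkins type \cite{PV}.

The same argument applies to $K(\Z/p,2)$, where it lifts to $Y(n)$ the pattern that Ravenel and Wilson \cite{RW} found in Morava $K$-theory. The parallel between iterated loop spaces and Eilenberg--Mac\,Lane spaces is due to Ravenel \cite{Rav98}; see also \cite{Kuhn,Tamaki}. For Theorem \ref{thm:B} we show that $b_{n+1,0}$ is a matrix coefficient of the map $\CP^\infty\to K(\Z/p,2)$ in $Y(n)$-homology. Relations among Eilenberg--Mac\,Lane spaces then become relations in $\pi_*Y(n)$. This last step uses the ambidexterity theorem of Carmeli, Schlank, and Yanovski \cite{CSY}.

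\medskip\noindent\textbf{Notation.} Fix an odd prime $p$ and $n\geq1$. Write $m=p^n$, $y=y(n)$, $Y=Y(n)$, $v=v_n$, $H=H\F_p$, and $K_d=K(\Z/p,d)$. Homology has $\F_p$ coefficients. The symbol $\doteq$ means equality up to a unit in $\F_p$.

\medskip\noindent\textbf{Outline.} Section \ref{sec:E2} collects facts about the $E_2$ page. Section \ref{sec:bar} computes differentials in two bar constructions, and Section \ref{sec:A} deduces Theorem \ref{thm:A}. Section \ref{sec:rho} studies the map $\CP^\infty\to K_2$, and Section \ref{sec:B} proves Theorem \ref{thm:B}.

\section{The localized $E_2$ page}\label{sec:E2}

We keep track of Adams filtration using $H$-synthetic spectra \cite{Pst,BHS}. The functor $\nu$ from spectra to synthetic spectra is symmetric monoidal, and it preserves cofiber sequences that are short exact in homology. We index $\pi_{k,s}$ by stem and filtration, so that $\tau\in\pi_{0,-1}\one$ and the categorical suspension is $\Sigma=\Sigma^{1,-1}$. The groups $\pi_{*,*}(\nu X/\tau)$ form the Adams $E_2$ page of $X$. More generally, applying $\nu$ to a simplicial spectrum, realizing, and reducing mod $\tau$ gives the hyper-Ext of the associated complex of comodules.

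A class survives to $E_{L+1}$ exactly when it lifts mod $\tau^L$, and the Bockstein of a lift represents $d_{L+1}$. The objects $\one/\tau^L$ are Postnikov truncations of $\one$. So they are $\E_\infty$-rings, and $\one/\tau^{2L}\to\one/\tau^L$ is a square-zero extension \cite[\S7.4.1]{HA}.

By change of rings, the Adams $E_2$ page of $y\wedge X$ is $\Ext_B(H_*X):=\Ext_B(\F_p,H_*X)$, where
$$B=\Lambda[\tau_n,\tau_{n+1},\dots]\otimes\F_p[\xi_{n+1},\xi_{n+2},\dots].$$
This Hopf algebra has a primitively generated quotient
$$B'=\Lambda[\tau_n,\dots,\tau_{2n}]\otimes\F_p[\xi_{n+1},\xi_{n+2},\dots]/(\xi_{n+i}^m).$$
Let $E=v^{-1}\Ext_{B'}(\F_p)$. This is the algebra \eqref{eq:E2}, and it fixes our choice of generators. The next lemma is standard \cite{MRS}.

\begin{lemma}\label{lem:loc}
The map $v^{-1}\Ext_B(\F_p)\to E$ is an isomorphism. A map of bounded below $B$-comodules that is an isomorphism on $Q_n$-homology is an isomorphism on $v^{-1}\Ext_B$.
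\end{lemma}
\begin{proof}
Let $P\subset B$ and $P'\subset B'$ be generated by the $\xi$'s. Then $\Ext_B(\F_p)=\Ext_P(\F_p[v_n,v_{n+1},\dots])$ and $E=\Ext_{P'}(R(n)_*)$. The coaction gives a map
$$v^{-1}\F_p[v_n,v_{n+1},\dots]\to P\,\square_{P'}R(n)_*=R(n)_*[\xi_{n+1}^m,\xi_{n+2}^m,\dots].$$
It sends $v_{2n+i}$ to $v\xi_{n+i}^m$ plus terms in the earlier $\xi$'s, so it is an isomorphism. The first claim follows by change of rings. For the second, filter the comodules by degree. The first possible differential in the resulting spectral sequence is $vQ_n$.
\end{proof}

We use the following low-degree facts, which are read off from $B$. The algebra $\Ext_B(\F_p)$ vanishes for $k<(2m-2)s$. Through stem $2pm-2$ it is spanned by the powers of $v$, by $h_{n+1,0}$ in stem $2pm-3$, and by $v_{n+1}$. In particular $v$ and $h_{n+1,0}$ are permanent cycles.

\begin{lemma}\label{lem:degrees}
The algebra $E$ vanishes in bidegree $(k,s)$ if $k<(2m-2)s$. It also vanishes if $k<0$ and $k+2s>-2m$. For $n\geq2$ it is one-dimensional in the bidegree of $b_{n+1,0}$.
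\end{lemma}
\begin{proof}
Each generator has stem $2mw-\lambda$, where $(w,\lambda,s)$ is
$$(p^i,\,2,\,1)\ \text{ for }v_{n+i},\qquad(p^{i+j},\,2p^j+1,\,1)\ \text{ for }h_{n+i,j},\qquad(p^{i+j+1},\,2p^{j+1}+2,\,2)\ \text{ for }b_{n+i,j}.$$
Extend $w$ and $\lambda$ additively to monomials. We have $2w\geq\lambda\geq2s$ on generators, with equality on $v$, so these inequalities hold on all monomials. Hence $k\geq(2m-2)w\geq(2m-2)s$ and $k+2s\leq2mw$. If $k<0$ then $w\leq-1$, which proves the second claim.

In the bidegree of $b_{n+1,0}$ the same inequalities force $w=p^2$. Thus $2w-\lambda=2p^2-2p-2$ and $\lambda-2s=2p-2$. The only generators with $2w-\lambda\leq2p^2-2p-2$ are $v$, $v_{n+1}$, $h_{n+1,0}$, and $b_{n+1,0}$. A monomial in the first three has $\lambda-2s\leq1$, so the only possibility is $b_{n+1,0}$.
\end{proof}

Let $\hY$ be the colimit of $\nu y$ under right multiplication by $v$. Then $\pi_{*,*}(\hY/\tau)=E$, and inverting $\tau$ gives $Y$. Since $\nu y$ is $\tau$-complete, $\pi_{k,s}\hY=0$ for $k<(2m-2)s$. This vanishing line gives convergence of the localized spectral sequence. It also shows that a map between objects with such a line is an equivalence once it is one mod $\tau$. In particular, left multiplication by $v$ is invertible on $\hY$, because $E$ is commutative. So $\hY$ is the localization of the $\E_1$-ring $\nu y$ at $v$, and is itself an $\E_1$-ring. Modules will be left modules.

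\section{Differentials in a bar construction}\label{sec:bar}

In this section spectra carry an extra grading, called \emph{weight}. The \emph{level} of a class of degree $k$ and weight $w$ is $k+2mw$, and the first index of $\pi_{*,*}$ will denote level.

Let $C=\Free_{\E_2}(S^{2m-1})$, with generator in weight one, so that $C\simeq\Sigma^\infty_+\Omega^2S^{2m+1}$. The diagonal $S^{2m-1}\to S^{2m-1}\oplus S^{2m-1}$ makes $C$ a graded cocommutative coalgebra. By \cite{CLM},
$$H_*C=\Lambda[x_0,x_1,\dots]\otimes\F_p[t_1,t_2,\dots],$$
where $x_c$ and $t_c$ are primitive of weight $p^c$ and degrees $2mp^c-1$ and $2mp^c-2$. The Milnor primitives act by $Q_jx_c\doteq t_{c-j}^{p^j}$ for $j<c$, and otherwise vanish on the generators.

Let $D$ be one of the following two augmented $\E_\infty$-rings. In each case $H_*D$ is a tensor product of exterior algebras on odd generators and of algebras $\F_p[a]/a^p$ on even generators. We also specify a subalgebra $D_0\subset H_*D$.
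\begin{enumerate}
\item[(i)] $D=\Sigma^\infty_+K_1$, in weight zero. The generators are $e$ of level $1$ and $a_{(j)}$ of level $2p^j$. The $a_{(j)}$ with $j<n$ generate $D_0$.
\item[(ii)] $D$ is the weightwise dual of $C$. The generators are $e_c$ of level $1$, dual to $x_c$, and $a_{i,j}$ of level $2p^j$, dual to $t_i^{p^j}$. The $e_c$ with $c\leq n$ and the $a_{i,j}$ with $j<n$ generate $D_0$.
\end{enumerate}
The algebra $\Tor^{H_*D}(\F_p,\F_p)$ has a divided power family $\gamma_k(e)\in\Tor_k$ for each odd generator. For each even generator it has an exterior class $\sigma a\in\Tor_1$ and a divided power family $\gamma_k(a)\in\Tor_{2k}$.

Given an even generator $a$ of $D_0$ of level $2p^j$, put $r=n-1-j$ and $q=p^r$. Exactly one generator $g=g(a)$ has level $2q$ and the same weight as $\gamma_q(a)$. It is $g(a_{(j)})=a_{(r)}$ in case (i), and $g(a_{i,j})=a_{i+j+1,r}$ in case (ii).

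\begin{lemma}\label{lem:input}
In both cases the following hold.
\begin{enumerate}
\item $H\wedge D$ is formal as an augmented $\E_\infty$-$H$-algebra. In particular, the homology of its bar construction is $\Tor^{H_*D}(\F_p,\F_p)$.
\item $D_0$ is a trivial $B$-comodule, and $D_0\subset H_*D$ is an isomorphism on $Q_n$-homology.
\item $Q_n\gamma_q(a)\neq0$ in the homology of the bar construction.
\end{enumerate}
\end{lemma}
\begin{proof}
The bar construction on $\Free_{\E_{k+1}}(X)$ is $\Free_{\E_k}(\Sigma X)$, and for connected graded objects the cobar construction inverts it. So in case (ii), $D$ is the bar construction on the dual of $\Free_{\E_1}(S^{2m})$. Likewise the bar construction on $D$ is dual to $\Free_{\E_3}(S^{2m-2})\simeq\Sigma^\infty_+\Omega^3S^{2m+1}$.

(1) Regrading by level is a symmetric monoidal equivalence of graded $H$-modules. After it, $H\wedge D$ is the bar construction on a discrete commutative algebra, namely $\F_p[\Z/p]$ or a divided power algebra. This is a commutative dga under the shuffle product, in which elements of positive degree have $p$-th power zero. Choosing cycles for the generators gives a quasi-isomorphism from $H_*D$.

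(2) In case (i), $D_0$ is the even homology below degree $2m$, and the claim is clear. In case (ii), $D_0$ is dual to
$$C_0=\Lambda[x_0,\dots,x_n]\otimes\F_p[t_1,t_2,\dots]/(t_i^m),$$
which is the $Q_n$-homology of $H_*C$. The reduced $B$-coaction preserves weights and primitives, and lowers degree by at least $2m-1$. So on generators it involves only the $t_i^{p^j}$ with $j\geq n$. Thus $B$ coacts trivially on $H_*C/(t_i^m)$, and hence on $C_0$.

(3) It suffices to show that in the dual Hopf algebra, the $q$-th power of the primitive dual to $\gamma_1(a)$ lies in the image of $Q_n$. In case (i) this is the identity $Q_nQ_r\iota\doteq(Q_{n-r}Q_0\iota)^{p^r}$ in $H^*K_2$.

In case (ii) it is the formula that motivates Conjecture \ref{conj} (see \cite{MRS,Tamaki}), and we recall a proof. The primitive generators of $H_*\Omega^3S^{2m+1}$ are $u_c$, $h'_{i,j}$, and $b'_{i,j}$, dual to $\gamma_1(e_c)$, $\sigma a_{i,j}$, and $\gamma_1(a_{i,j})$. By weight and degree, the primitive $Q_nh'_{i+j+1,r}$ is a multiple of $(b'_{i,j})^q$, so we need only show that it is nonzero. The James--Hopf map to $\Omega^3S^{2mp+1}$ lowers the first index by one, so we may assume $i=1$, at the cost of changing the sphere. The homology suspension shows that $Q_lu_{n+1}\doteq h'_{n+1-l,l}$ for $l\leq n$. Hence
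$$Q_nh'_{j+2,r}\doteq Q_nQ_ru_{n+1}\doteq Q_rh'_{1,n}.$$
The class $h'_{1,0}$ is stably spherical, because $\pi_{2p-4}S_{(p)}=0$. The resulting map from a free $\E_2$-ring sends $x_l$ to $h'_{1,l}$ and $t_l$ to $b'_{1,l-1}$, up to units \cite{CLM}. So $Q_rh'_{1,n}\doteq(b'_{1,j})^q$.
\end{proof}

Let $T=\one\otimes_{\nu D}\one$. This is a synthetic $\E_\infty$-ring. Mod $\tau$ it is the bar complex of $H_*D$, with words of length $k$ in filtration $-k$. By Lemmas \ref{lem:loc} and \ref{lem:input}(2), the algebra $\Tor^{D_0}(\F_p,\F_p)$ maps to $\pi_{*,*}(\nu y\otimes T/\tau)$, and
\begin{equation}\label{eq:ET}
\pi_{*,*}(\hY\otimes T/\tau)\cong E\otimes\Tor^{D_0}(\F_p,\F_p).
\end{equation}

\begin{proposition}\label{prop:key}
Let $e$ be an odd generator and $a$ an even generator of $D_0$. The following hold in $\nu y\otimes T$.
\begin{enumerate}
\item Every $\gamma_k(e)$ lifts mod $\tau^m$.
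\item The classes $\sigma a$ and $\gamma_k(a)$ for $k<q$ lift to $\pi_{*,*}(\nu y\otimes T)$.
\item For $k\geq q$, the class $\gamma_k(a)$ has a lift mod $\tau^{2q-1}$ whose Bockstein reduces mod $\tau$ to a unit multiple of $v\cdot\sigma g\cdot\gamma_{k-q}(a)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $I$ be the fiber of $\nu y\to\nu H$, so that $\Sigma I=\nu(H/y)$. The bottom Postnikov section of the $y$-bimodule $H/y$ gives a bimodule map $I\to\Sigma^{2m-2,1}\nu H$. Call its fiber $I'$. The composite $\nu H\to\Sigma I\to\Sigma^{2m-1,0}\nu H$ is induced by the first $k$-invariant $Q_n$ of $y$. Let $\ol D$ be the augmentation ideal of $D$, whose cells have level at least $1$. The low-degree description of $\Ext_B(\F_p)$ gives the following bounds.
\begin{quote}
$(*)$ The homotopy groups of $I\otimes\nu D/\tau^L$, $I\otimes\nu\ol D/\tau^L$, and $I'\otimes\nu D/\tau^L$ vanish in filtrations below $2-L$. They also vanish in levels below $2m-2$, $2m-1$, and $4m-4$, respectively.
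\end{quote}

Similarly, reduced classes of level less than $2m$ in $\nu H\otimes T$ lift to $\nu y\otimes T$, uniquely mod $\tau$. This applies to $\sigma a$ and to $\gamma_{p^u}(a)$ for $u<r$. Taking products proves (2).

\emph{Step 1: a ring map mod a power of $\tau$.}
Take the free $\E_1$-ring on a sphere with the degree and weight of $a$, truncate it by setting $a^p=0$, and apply $\nu$. Call the result $F$. For $e$, do the same with $e^2=0$. The bar construction on $F$ has at most one cell for each power of the generator. So it is a sum of spheres $z_k$ for $k\geq0$, of filtration $-k$ and level $\lambda_k$. Here $\lambda_k=2k$ for $e$, while for $a$
$$\lambda_{2k}=2k(p^{j+1}+1),\qquad\lambda_{2k+1}=\lambda_{2k}+2p^j+1.$$
Thus $F$ is built from $\E_1$-cells $\Sigma^{-1}z_k$ for $k\geq1$. As a bimodule over itself it is built from cells $z_k$ for $k\geq0$.

Formality gives a map of augmented $\E_1$-rings $f_H\colon F\to\nu H\otimes\nu D$. The obstructions to lifting it to a map $f\colon F\to\nu y\otimes\nu D/\tau^L$ lie in $\pi_{\lambda_k-2,\,2-k}(I\otimes\nu\ol D/\tau^L)$. By $(*)$ this group vanishes if $k>L$ or $\lambda_k\leq2m$. So $f$ exists whenever $\lambda_L\leq2m$.

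Let $Q=\Sigma^{-1}\ol T$ be the $\E_1$-indecomposables of $\nu D$. There is a canonical ring map $\nu D\to\one\oplus Q$ to the trivial square-zero extension. An augmented ring map $F\to\nu y\otimes(\one\oplus Q)/\tau^L$ is the same as a family of classes $\tilde z_k\in\pi_{\lambda_k,-k}(\nu y\otimes\ol T/\tau^L)$ for $k\geq1$. The family obtained from $f$ lifts the classes $\gamma_k(e)$, or the classes $\gamma_k(a)$ and $\sigma a\,\gamma_k(a)$. Taking $L=m$ for $e$ proves (1).

For $a$ we take $L=q$. Since $3q\leq m$, we have
\begin{equation}\label{eq:ineq}
\lambda_q<2m-1,\qquad\lambda_{q-1}+2q<2m-1,\qquad\lambda_{2q}=2m+2q<4m-2,
\end{equation}
and the first inequality shows that $f$ exists.

\emph{Step 2: Hochschild cochains.}
Using $f$, let $Z(M)$ be the graded object of $F$-bimodule maps $F\to M/\tau^q$, for $M$ a bimodule over $\nu y\otimes\nu D$. Let $Z^+(M)$ be the fiber of $Z(M)\to M/\tau^q$. These have cup products. The group $\pi_{\lambda,s}Z(M)$ has a complete filtration by subquotients of $\pi_{\lambda+\lambda_k,\,s-k}(M/\tau^q)$ for $k\geq0$. The same holds for $Z^+$ with $k\geq1$.

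Consider $Z(\nu H\otimes\nu D)$. It receives $H_*D$, because $\nu H\otimes\nu D$ is commutative. It also receives the standard Hochschild classes $\eta$ and $\zeta$ of $\F_p[a]/a^p$, dual to $z_1$ and $z_2$. Its homotopy is topologically free over $H_*D[\tau]/\tau^q$ on the classes $z_{2k+\epsilon}^\vee=\eta^\epsilon\zeta^k$, where $\epsilon\in\{0,1\}$.

We claim that $\eta$ and $\zeta$ lift to $Z^+(\nu y\otimes\nu D)$, and that each generator of $H_*D$ of level at most $2q$ lifts to $Z(\nu y\otimes\nu\ol D)$. By the filtration bound in $(*)$, only the cells $z_k$ with $k\leq q$, $k\leq q+1$, and $k\leq q-1$, respectively, can carry an obstruction. These obstructions have level at most $\lambda_{q-1}+2q-1$, so they vanish by $(*)$ and \eqref{eq:ineq}.

Likewise, $1\in Z(\nu H\otimes\nu D)$ lifts along $I\to\Sigma^{2m-2,1}\nu H$ to a class $\tilde v\in\pi_{2m-2,1}Z(I\otimes\nu D)$. The obstructions have coefficients in $I'$ and level at most $2m-3+\lambda_q<4m-4$. The same estimates show that all these lifts are unique mod $\tau$.

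\emph{Step 3: the next obstruction.}
The map $\one/\tau^{2q}\to\one/\tau^q$ is a square-zero extension. So the obstruction to lifting $f$ mod $\tau^{2q}$, compatibly with $f_H$, is a class
$$\theta\in\pi_{-2,\,q+2}\,Z^+(I\otimes\nu\ol D).$$
Its image under $I\to\Sigma^{2m-2,1}\nu H$ has the form $\sum_{q<k\leq2q}\tau^{k-q-1}o_kz_k^\vee$, where $o_k\in H_*\ol D$ has level $\lambda_k-2m\leq2q$. This image determines $\theta$. Indeed, with coefficients in $I'$, the cells with $k>2q$ contribute nothing for filtration reasons, and the others contribute nothing because $\lambda_{2q}-2<4m-4$. Writing $o_k$ as a polynomial in the generators and using the lifts of Step 2, we obtain
\begin{equation}\label{eq:theta}
\theta=\tilde v\sum_{q<k\leq2q}\tau^{k-q-1}\,o_k\,z_k^\vee.
\end{equation}

\emph{Step 4: passing to indecomposables.}
Apply $\nu D\to\one\oplus Q$ to \eqref{eq:theta}. By naturality, the value of the result on $z_k$ is the obstruction to lifting $\tilde z_k$ mod $\tau^{2q}$, compatibly with its lift $z_k^H\in\pi_{*,*}(\nu H\otimes T)$ given by $f_H$. Products of two generators become zero, so each $o_k$ may be replaced by its linear part $\ell_k$.

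Suppose that $k\leq2q$ and that $\ell_{k'}=0$ for all $k'<k$. Evaluating on $z_k$ and applying $I\to\Sigma^{2m-2,1}\nu H$ gives
$$Q_nz_k^H\doteq\tau^{k-1}\sigma\ell_k\pmod{\tau^{2q}}.$$
By formality, $\pi_{*,*}(\nu H\otimes\ol T)$ is free over $\F_p[\tau]$ on classes of negative filtration. So this congruence is an equality. If $k<2q$, then $z_k^H$ is a product of classes of level less than $2m$, all killed by the derivation $Q_n$. Hence $\ell_k=0$ for $k<2q$. For $k=2q$, Lemma \ref{lem:input}(3) gives $\ell_{2q}\doteq g$.

The image of $\theta$ is therefore a unit multiple of $\tau^{q-1}\tilde v\,g\,\zeta^q$. So each $\tilde z_k$ has a lift mod $\tau^{2q-1}$ whose Bockstein mod $\tau$ is a unit multiple of $(\tilde vg\zeta^q)(z_k)$.

This last class can be computed algebraically. By uniqueness mod $\tau$, the cochain $\tilde v$ reduces to $v$, and $g$ and $\zeta$ come from the algebra $\F_p[a,g]/(a^p,g^p)$ with trivial coaction. (Treat $a$ and $g$ as separate variables even if they coincide in $D_0$.) The cocycle $g\zeta^q$ induces a coderivation from the bar construction on $\F_p[a]/a^p$ to the bar construction on this algebra. Counting powers of $a$ and $g$, it sends $z_k$ to $c_k\,\sigma g\,z_{k-2q}$ for scalars $c_k$, with $c_{2q}=\pm1$. Comparing coefficients of $\sigma g\otimes z_{k-2q}$ in the coderivation identity gives $c_k=\pm c_{2q}$. This proves (3).
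\end{proof}

Let $G$ be the tensor product of the following synthetic spectra:
\begin{itemize}
\item for each even generator $a$ of $D_0$, the sum of spheres $\gamma_k(a)$ for $k<q$, and of shifted copies of $\one/\tau^{2q-1}$ with cells $\gamma_k(a)$ and $v\,\sigma g\,\gamma_{k-q}(a)$ for $k\geq q$;
\item for each even generator $a$ of $D_0$ that is not of the form $g(a')$, the sum of two spheres $1$ and $\sigma a$;
\item for each odd generator $e$ of $D_0$, the sum of spheres $\gamma_k(e)$ for $k\geq0$.
\end{itemize}

\begin{corollary}\label{cor:split}
There is an equivalence of $\hY/\tau^m$-modules $\hY\otimes G/\tau^m\simeq\hY\otimes T/\tau^m$. Mod $\tau$ it takes each cell to a unit multiple of the monomial of the same name. In case (i) there is such an equivalence $\hY\otimes G\simeq\hY\otimes T$ without reducing mod $\tau^m$.
\end{corollary}
\begin{proof}
Proposition \ref{prop:key} maps each tensor factor to the ring $\nu y\otimes T/\tau^m$. Multiply these maps together. The assignment $a\mapsto g(a)$ is injective, so the cells of $G$ go to an $E$-basis of \eqref{eq:ET}. In case (i) the algebra $D_0$ has no odd generators. The map then exists before reducing, and it is an equivalence by the vanishing line.
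\end{proof}

\section{Differentials for $Y(n)$}\label{sec:A}

We recall the construction of $y$ from \cite{MRS}. Looping a James--Hopf fibration gives a $p$-local fiber sequence of loop maps
$$\Omega J_{m-1}S^2\to\Omega^2S^3\to\Omega^2S^{2m+1},$$
which is a short exact sequence of Hopf algebras in homology. The spectrum $H$ is a Thom spectrum over $\Omega^2S^3$, and $y$ is its restriction to the fiber. Thomifying the two-sided cobar constructions gives a map of cosimplicial $\E_1$-rings
\begin{equation}\label{eq:cosimp}
y\wedge C^{\wedge\bullet}\to H\wedge C^{\wedge\bullet},
\end{equation}
where $C$ coacts trivially on $y$ and by the Thom diagonal on $H$. The coproduct on $C$ here is the graded one of Section \ref{sec:bar}. Indeed, $S^{2m-1}$ is a suspension, so its diagonal lifts to the wedge, coherently coassociatively.

Let $D$ and $T$ be as in case (ii). Let $T^\vee$ be the sum over all weights of the duals of the weight pieces of $T$. Each of these duals is the totalization of a weight piece of $\nu C^{\otimes\bullet}$. By Lemma \ref{lem:loc}, $\pi_{*,*}(\hY\otimes T^\vee/\tau)\cong E\otimes\Ext_{C_0}(\F_p)$, and this isomorphism is dual to \eqref{eq:ET}.

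\begin{lemma}\label{lem:mu}
There is a map of $\hY/\tau^m$-modules $\mu\colon\hY\otimes T^\vee/\tau^m\to\hY/\tau^m$. Mod $\tau$, its restriction to $\Ext_{C_0}(\F_p)$ is induced by an isomorphism of Hopf algebras $C_0\cong B'$.
\end{lemma}
\begin{proof}
The homology of $H\wedge C^{\wedge\bullet}$ is a resolution of $H_*y$ by extended comodules. So $\nu y\to\Tot\nu(H\wedge C^{\wedge\bullet})$ is an equivalence mod $\tau$, and hence mod $\tau^m$. To obtain $\mu$, apply $\nu$ to \eqref{eq:cosimp}, totalize, and invert $v$.

Mod $\tau$, change of rings identifies $\mu$ with the map on $v^{-1}\Ext_B$ induced by the map of cobar complexes
$$\Omega(\F_p,H_*C,\F_p)\to\Omega(B,H_*C,\F_p)\simeq\F_p.$$
Let $\G\supset\G'$ and $\A\supset\A'$ be the graded group schemes represented by $B$, $B'$, $H_*C$, and $C_0$. The group $\G$ acts on $\A$. By the Thom isomorphism, the coaction of $H_*C$ on $B$ makes $\G$ into a $\G$-equivariant $\A$-torsor. Trivializing it at the identity gives a crossed homomorphism $c\colon\G\to\A$ that is an isomorphism of schemes.

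We claim that $c$ restricts to a group isomorphism $\G'\to\A'$. The composite $H_*C\xrightarrow{c^*}B\to B'$ kills each $t_i^m$, since $m$-th powers of positive-degree elements vanish in $B'$. The action on $H_*C/(t_i^m)$ is trivial, so $c|_{\G'}$ is a homomorphism. Its dual therefore kills $x_l$ for $l>n$, as $B'$ has no primitives in that degree. We get a surjection of Hopf algebras $C_0\to B'$, and the two sides have the same Poincar\'e series. This proves the claim.

By Lemma \ref{lem:loc} we may compute $\mu$ after restricting to $\G'$ and $\A'$. There $\Omega(B',C_0,\F_p)$ is the cobar resolution for $B'\cong C_0$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For degree reasons, the isomorphism $C_0\cong B'$ sends $x_c$ to $\tau_{n+c}$ and $t_i$ to $\xi_{n+i}$, up to units. Dualize Corollary \ref{cor:split} in each weight and compose with $\mu$. This gives a map $G^\vee\to\hY/\tau^m$. Mod $\tau$ and up to units, it takes the duals of $\gamma_1(e_c)$, $\sigma a_{i,j}$, and $\gamma_k(a_{i,j})$ to $v_{n+c}$, $h_{n+i,j}$, and $b_{n+i,j}^k$.

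The summand of $G$ with cells $\gamma_q(a_{i,j})$ and $v\,\sigma a_{i+j+1,r}$ dualizes to a shift of $\one/\tau^{2q-1}$. So $h_{n+i+j+1,r}$ survives to $E_{2q}$, and
$$d_{2q}(v^{-1}h_{n+i+j+1,r})\doteq b_{n+i,j}^q.$$
Since $j=n-1-r$, this is the required differential.

The classes $v_{n+c}$, the $h_{n+i,j}$ with $i+j\leq n$, and the $b_{n+i,j}$ with $j\leq n-2$ come from sphere summands of $G^\vee$. They lift mod $\tau^m$, and so support no $d_l$ with $l\leq m$. We have now accounted for every generator of $E$, and the Leibniz rule determines all pages through $E_{m+1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:growth}]
The image is detected in filtrations $s\geq0$, so by monomials with $k-(2m-2)s\leq N$. In the notation of Lemma \ref{lem:degrees}, this quantity is additive, vanishes on $v$, and is at least $w$ on every other generator. So the exponents of $v_{n+1},\dots,v_{2n}$ are at most $N$, and only those $b_{n+i,j}$ with $p^i\leq N$ occur. The stem determines the exponent of $v$. Theorem \ref{thm:A} leaves $O(N^n\prod_jN^{n-1-j})$ monomials.
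\end{proof}

\section{The map $\CP^\infty\to K(\Z/p,2)$}\label{sec:rho}

From now on $n\geq2$, and $T$ is as in case (i), so that inverting $\tau$ in $T$ gives $\Sigma^\infty_+K_2$. By Corollary \ref{cor:split}, $Y_*K_2$ is free on the classes
$$\kappa_J=\prod_{j=0}^{n-2}\gamma_{k_j}(a_{(j)}),\qquad J=(k_j),\quad0\leq k_j<p^{n-1-j},$$
which come from $y_*K_2$. The functional that takes the coefficient of $\kappa_J$ lifts to a map from $T$ to a shift of $\hY$. Mod $\tau$, this map is the dual basis element in \eqref{eq:ET}. Write $\phi_j$ for the coefficient of $\gamma_1(a_{(j)})$. The coproduct on $T$ defines cup products $\phi^J=\prod\phi_j^{k_j}$. Mod $\tau$, the product $\phi^J$ agrees up to a unit with the coefficient of $\kappa_J$.

Let $\rho\colon\CP^\infty\to K_2$ be reduction mod $p$. It is obtained by applying the bar construction to $S^1\to K_1$, so it lifts to a map $\one\otimes_{\nu S^1_+}\one\to T$. The source has cells in bidegrees $(2l,-l)$. For $l\leq m$ these cells lift to $\nu y$-homology, by connectivity. Let $\beta_l\in y_{2l}\CP^\infty$ be the resulting classes.

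\begin{proposition}\label{prop:coef}
The coefficient of $\gamma_1(a_{(0)})$ in $\rho_*\beta_{p^2}$ is detected by a unit multiple of $v^{-p^2}b_{n+1,0}$. If $n\geq4$, the coefficient of $\gamma_{p^2}(a_{(0)})$ in $\rho_*\beta_{p^4}$ is detected by a unit multiple of $v^{-p^4}b_{n+1,0}^{p^2}$.
\end{proposition}
\begin{proof}
We work mod $\tau$. Then $\rho^*\phi_0$ is a power series in $E[[\iota]]$, where $\iota^l$ is dual to $\beta_l$. The second claim follows from the first by raising this series to the power $p^2$. By Lemma \ref{lem:degrees}, the first claim may be checked after passing to the quotient $B''=\Lambda[\tau_n]\otimes\F_p[\xi]/\xi^p$ of $B'$, where $\xi=\xi_{n+1}$.

Write $H^*K_1=\Lambda[x]\otimes\F_p[t]$. The Ext groups over $B''$ from the bar complex of $H_*K_1$ to $\F_p$ are the cohomology of the semidirect product of $B''$ and $H^*K_1$. In that Hopf algebra, the reduced coproducts of $x$ and $t$ are $\pm\tau_n\otimes t^m$ and $\pm\xi\otimes t^{pm}$. As usual, its cohomology is computed by the cobar complex of $\F_p[\xi,t]/\xi^p$ with coefficients in $\F_p[v,\iota]$, where $d\iota=\pm v\,t^m$.

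Apply Witt vectors of length two to the cosimplicial ring underlying the cobar complex of $\F_p[\xi,t]/\xi^p$. Write $[-]$ for the Teichm\"uller lift and $V$ for the Verschiebung. There are $2$-cochains $b$, $b'$, and $c$ with
$$d[\xi]=Vb,\qquad d[t^{pm}]=Vb',\qquad d[t]=\pm[\xi]\cup[t^{pm}]+Vc,$$
and $b$ represents $\pm b_{n+1,0}$. Apply $d$ to the last equation and use $Vz\cdot[z']=V(z\,z'^p)$. Since $\xi^p=0$, we get $dc=\pm b\cup t^{p^2m}$. Also $d(\iota^{p^2})=\pm v^{p^2}t^{p^2m}$. So for a suitable sign,
$$\omega=v^{p^2}c\pm b\,\iota^{p^2}$$
is a cocycle.

Restricting to $D_0$ sets $t^m=0$ and $\iota=0$, and turns $c$ into the standard cocycle dual to $\gamma_1(a_{(0)})$. So $\omega\doteq v^{p^2}\phi_0$ after inverting $v$. Restricting along $\rho$ sets $t=0$, which gives $\rho^*\omega=\pm b\,\iota^{p^2}$.
\end{proof}

\begin{lemma}\label{lem:skeleton}
A class in $Y_*K_2$ that comes from the $d$-skeleton is a linear combination of the $\kappa_J$ of degree at most $d$.
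\end{lemma}
\begin{proof}
Let $d_j=2p^{j+1}+2$ be the degree of $\gamma_1(a_{(j)})$. A homology class $z$ of degree $d'<d_j$ has bar filtration at most $d'/2$. So it lifts to $\nu y\otimes T$ in filtration at least $-d'/2$. Then $\phi_j(z)\in\pi_{k,s}\hY$ with $k<0$ and $k+2s\geq4-d_j>-2m$. This group vanishes by Lemma \ref{lem:degrees}. In this range, the $Y$-homology of a minimal skeleton is free on its homology classes. Hence $\phi_j$ is null on the $(d_j-1)$-skeleton, and so $\phi^J$ is null on all skeleta of dimension less than $|\kappa_J|$.

Mod $\tau$, the matrix $(\phi^J(\kappa_{J'}))$ is diagonal with unit entries. So it is invertible, and so is each of its principal submatrices. Given $z$ from the $d$-skeleton, choose a combination $z'$ of the $\kappa_J$ of degree at most $d$ with $\phi^J(z-z')=0$ whenever $|\kappa_J|\leq d$. The remaining $\phi^J$ vanish on both $z$ and $z'$. Hence $z=z'$.
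\end{proof}

\section{Failure of collapse}\label{sec:B}

We need bases for the $Y$-homology of two more Eilenberg--Mac\,Lane spaces.

\begin{lemma}\label{lem:free}
Let $X$ be a $\pi$-finite space. A finite set of classes in $Y_*X$ is a $Y_*$-basis if its Hurewicz image is a $K(n)_*Y$-basis of $K(n)_*(Y\wedge X_+)=K(n)_*Y\otimes_{K(n)_*}K(n)_*X$.
\end{lemma}
\begin{proof}
The ring $y$ is $K(i)$-acyclic for $i<n$. By the nilpotence theorem \cite{HS}, its unit therefore factors through a finite complex of type at least $n$. By Lemma \ref{lem:loc}, $Y$ annihilates a finite complex of type $n+1$ with $Q_n$-acyclic homology. Together these facts show that every $Y$-module is local for the height $n$ telescope.

For such local spectra, cochains and chains on a $\pi$-finite space are naturally equivalent \cite{CSY}. Hence $N\mapsto N^X$ preserves colimits of $Y$-modules, which says that $Y\wedge X_+$ is a compact $Y$-module. The given classes define a map to it from a finite free module. The cofiber $M$ is compact and $K(n)$-acyclic. The ring $\mathrm{End}_Y(M)$ lies in the thick subcategory generated by $M$, so it is telescopically local and $K(n)$-acyclic. It is zero by the nilpotence theorem, so $M=0$.
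\end{proof}

Write $\circ$ for the pairings induced by the cup product. Let $K'_d=K(\Z/p^2,d)$, and let $\mathrm{in}\colon K_d\to K'_d$ and $\mathrm{pr}\colon K'_d\to K_d$ be the usual maps. They satisfy $\mathrm{in}_*z\circ z'=\mathrm{in}_*(z\circ\mathrm{pr}_*z')$. Write $a_l$ and $a'_l$ for the standard classes of degree $2l$ on $K_1$ and $K'_1$, and put $a_{(i)}=a_{p^i}$ and $a'_{(i)}=a'_{p^i}$. We use the following results of Ravenel and Wilson \cite{RW}.
\begin{itemize}
\item The monomials with exponents less than $p$ in the classes $a_{(i_1)}\circ\dots\circ a_{(i_d)}$, for $i_1<\dots<i_d<n$, form a basis of $K(n)_*K_d$. We call these \emph{standard}. The $p$-th power of such a class is zero or, up to sign, a positive power of $v_n$ times another.
\item The $a_{(i)}$ anticommute under $\circ$, as do the $a'_{(i)}$.
\item $K(2)_*K'_2$ is free over $K(2)_*K_2$ on the powers $(a'_{(3)}\circ a'_{(2)})^l$ with $l<p$.
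\end{itemize}
The $a_l$ with $l<m$ lift to $y_*K_1$, and the Hurewicz image of a lift is $1\otimes a_l$ plus terms involving $a_{l'}$ with $l'<l$. So the Hurewicz images of the standard monomials are triangular with respect to degree. By Lemma \ref{lem:free}, the standard monomials form a basis of $Y_*K_d$.

\subsection*{Height two}
Let $n=2$, and let $h\in\pi_{2p^3-3}y$ be detected by $h_{3,0}$. The only class in the reduced Adams $E_2$ page of $y\wedge\CP^\infty$ that could lie in stem $2p^3-1$ is $h_{3,0}\beta_1$. It vanishes, because the coaction on the cell of dimension $2p^3$ contains $\xi_3\otimes\beta_1$. Thus
\begin{equation}\label{eq:hbeta}
h\beta_1=0\quad\text{in }y_*\CP^\infty.
\end{equation}

\begin{lemma}\label{lem:inj}
For $n=2$, the map $\mathrm{in}_*\colon Y_*K_2\to Y_*K'_2$ is injective.
\end{lemma}
\begin{proof}
We first show that $ha'_1=0$ in $y_*K'_1$. The space $K'_1$ is the circle bundle of $L^{\otimes p^2}$ over $\CP^\infty$, where $L$ is the tautological bundle. By \eqref{eq:hbeta}, $ha'_1$ is the boundary of a class $z$ of degree $2p^3$ on the Thom space.

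The ring $BP\wedge y$ has even homotopy, so $h$ maps to zero in it. It is complex oriented with $[p^2](t)\equiv0$ mod $t^{p^4}$, so the boundary map in its Gysin sequence is injective in this degree. Hence $z$ maps to zero in $(BP\wedge y)$-homology. But the Thom space has only even cells, and $\pi_{2i}y\to BP_{2i}y$ is injective for $2i\leq2p^3-2$. Comparing Atiyah--Hirzebruch spectral sequences gives $z=0$.

So there is a class $\alpha$ of degree $2p^3$ in the cofiber of $a'_1\colon\Sigma^2y\to y\wedge K'_1$ whose boundary is $h$. Since $h$ has Adams filtration one, the image of $\alpha$ in $H_*K'_1$ is a unit multiple of $a'_{(3)}$.

The operation $Q_2$ vanishes on $H_*K'_1$, so $a'_{(2)}$ lifts to $y_*K'_1$. Its image $\mathrm{pr}_*a'_{(2)}$ is zero in $H_*K_1$, and is therefore a multiple of $va_1$. Thus $a_1\circ\mathrm{pr}_*a'_{(2)}$ is a multiple of $v(a_1\circ a_1)$. This vanishes, because $a_1\circ a_1=0$ in $y_4K_2=H_4K_2$. Now $a'_1=\mathrm{in}_*a_1$, so $\alpha\circ a'_{(2)}$ defines a class in $y_*(K'_2,K_2)$, and we have just shown that its boundary is zero. Lift it to $\kappa'\in y_*K'_2$.

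Modulo the image of $\mathrm{in}_*$, the $K(2)$-Hurewicz image of $\kappa'$ is a combination of the $a'_k\circ a'_l$ with $k\leq p^3$ and $l\leq p^2$, and $a'_{(3)}\circ a'_{(2)}$ has a unit coefficient. Every other term lies in the image of $\mathrm{in}_*$. This follows from the distributive law, since $a'_l$ is in that image for $l<p^2$ and $a'_{(2)}\circ a'_{(2)}=0$. By Lemma \ref{lem:free}, the classes $\mathrm{in}_*(a_{(0)}\circ a_{(1)})^k\cdot(\kappa')^l$ with $k,l<p$ form a basis of $Y_*K'_2$. Those with $l=0$ are the image of a basis of $Y_*K_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(1)]
The composite $\mathrm{in}\circ\rho$ factors through the $p$-th power map $[p]$ of $\CP^\infty$. The class $[p]_*\beta_{p^2}$ vanishes in ordinary homology, so it is a multiple of $v\beta_1$. By \eqref{eq:hbeta} it is annihilated by $h'=vhv^{-1}$, which is also detected by $h_{3,0}$. Lemma \ref{lem:inj} gives $h'\cdot\rho_*\beta_{p^2}=0$.

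Take the coefficient of $\gamma_1(a_{(0)})$ and apply Proposition \ref{prop:coef}. We find that $h'$ annihilates an element detected by $v^{-p^2}b_{3,0}$. So the permanent cycle $h_{3,0}b_{3,0}$ is zero on $E_\infty$. It is nonzero on $E_{p^2+1}$ by Theorem \ref{thm:A}.
\end{proof}

\subsection*{Heights at least four}
Let $n\geq4$. In degrees at most $2p^4$, the reduced $y$-homology of $K_3$ agrees with its ordinary homology, so we may compute products there. Put $\beta_{(i)}=\rho_*\beta_{p^i}$.

We use the Hopf ring description of $H_*K_d$ \cite[\S8]{Wilson}. The algebra $H_*K_3$ is generated by classes of the forms $e\circ z$, $\beta_{(i)}\circ a_{(j)}$, and $a_{(i)}\circ a_{(j)}\circ a_{(k)}$, and their $p$-th powers vanish. The even generators of $H_*K_2$ are the $\beta_{(i)}$ and the $a_{(i)}\circ a_{(j)}$. So for degree reasons,
\begin{equation}\label{eq:circle}
\gamma_{p^k}(a_{(j)})\doteq a_{(k)}\circ a_{(k+j+1)}\quad\text{modulo decomposables.}
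\end{equation}

\begin{lemma}\label{lem:dec}
Let $0<d\leq2p^4$. In $Y_*K_3$, every class of $H_dK_3$ is a linear combination of standard monomials of positive degree at most $d$. A decomposable class is a linear combination of decomposable standard monomials.
\end{lemma}
\begin{proof}
We use induction on $d$. For $i<d$, the hypothesis says that the standard monomials of positive degree at most $i$ span the image of the reduced $Y$-homology of the $i$-skeleton. In particular, their span is closed under right multiplication by $Y_*$.

So a product of two classes of positive degree and total degree $d$ is a linear combination of products $\kappa\kappa'$ of nontrivial standard monomials, of total degree at most $d$. Each such product can be computed in $H_*K_3$, where it is zero or a decomposable standard monomial.

It remains to treat the generators. We have $e\circ z=0$ in $Y_*K_3$, because $Q_na_m\doteq e$ implies $ve=0$ in $y_*K_1$. By Lemma \ref{lem:skeleton}, $\beta_{(i)}\circ a_{(j)}$ is a linear combination of classes $\kappa_J\circ a_{(j)}$ of degree at most $d$. By \eqref{eq:circle} and the distributive law, each of these is a decomposable class plus a multiple of a threefold circle product of $a$'s.
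\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(2)]
Let $\psi\colon Y_*K_3\to Y_*$ take the coefficient of $a_{(0)}\circ a_{(1)}\circ a_{(3)}$. By Lemma \ref{lem:dec}, it kills decomposable homology classes of degree at most $2p^4$. Let $z$ be the coefficient of $\gamma_{p^2}(a_{(0)})$ in $\beta_{(4)}$, and let $z'$ be the coefficient of $\gamma_1(a_{(0)})$ in $\beta_{(2)}$.

By Lemma \ref{lem:skeleton} and \eqref{eq:circle}, $\beta_{(i)}$ is a linear combination of decomposable classes and of classes $a_{(k)}\circ a_{(l)}$ with $k<l<i$, all of degree at most $2p^i$. For distinct $i,j\leq3$ it follows that
$$\psi(\beta_{(i)}\circ a_{(j)})\doteq\begin{cases}z'&\text{if }(i,j)=(2,3),\\0&\text{otherwise.}\end{cases}$$

Let $\delta\colon K_2\to K_3$ represent the Bockstein. It is a loop map, so it preserves decomposables. Since the Bockstein is a derivation,
$$\delta_*(a_{(k)}\circ a_{(l)})\equiv\pm\beta_{(k)}\circ a_{(l)}\pm\beta_{(l)}\circ a_{(k)}$$
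modulo decomposables in $H_*K_3$. Hence, among the $\kappa_J$ of degree at most $2p^4$, the functional $\psi\delta_*$ can be nonzero only on $\gamma_{p^2}(a_{(0)})$. There its value is a unit multiple of $z'$.

The composite $\delta\rho$ is null, because $\rho$ is the reduction of an integral class. Therefore
$$0=\psi\delta_*\beta_{(4)}\doteq zz'.$$
By Proposition \ref{prop:coef}, the permanent cycle $b_{n+1,0}^{p^2+1}$ is zero on $E_\infty$. Since $p^2+1<p^{n-1}$, it is nonzero on $E_{p^n+1}$ by Theorem \ref{thm:A}.
\end{proof}

\begin{thebibliography}{BBBCX}
\bibitem[BBBCX]{BBBCX} A. Beaudry, M. Behrens, P. Bhattacharya, D. Culver, and Z. Xu, \emph{The telescope conjecture at height 2 and the tmf resolution}, J. Topol. 14 (2021).
\bibitem[BR]{BR} E. Belmont and R. Ray, \emph{Towards the $p=3$ Kervaire invariant problem: The $E_2$-page for the homotopy fixed points spectral sequence computing $\pi_*(E_6^{hC_9})$}, arXiv:2507.10157.
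\bibitem[Bur]{Burklund} R. Burklund, \emph{How big are the stable homotopy groups of spheres?}, with an appendix joint with A. Senger, arXiv:2203.00670.
\bibitem[BHLS]{BHLS} R. Burklund, J. Hahn, I. Levy, and T. Schlank, \emph{$K$-theoretic counterexamples to Ravenel's telescope conjecture}, arXiv:2310.17459.
\bibitem[BHS]{BHS} R. Burklund, J. Hahn, and A. Senger, \emph{On the boundaries of highly connected, almost closed manifolds}, Acta Math. 231 (2023).
\bibitem[CSY]{CSY} S. Carmeli, T. Schlank, and L. Yanovski, \emph{Ambidexterity in chromatic homotopy theory}, Invent. Math. 228 (2022).
\bibitem[CLM]{CLM} F. Cohen, T. Lada, and J. P. May, \emph{The homology of iterated loop spaces}, Lecture Notes in Math. 533, Springer, 1976.
\bibitem[HS]{HS} M. Hopkins and J. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998).
\bibitem[Kuh]{Kuhn} N. Kuhn, \emph{New relationships among loopspaces, symmetric products, and Eilenberg MacLane spaces}, Progr. Math. 196, Birkh\"auser, 2001.
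\bibitem[Lur]{HA} J. Lurie, \emph{Higher algebra}, 2017.
\bibitem[MRS]{MRS} M. Mahowald, D. Ravenel, and P. Shick, \emph{The triple loop space approach to the telescope conjecture}, Contemp. Math. 271 (2001).
\bibitem[Mil]{Miller} H. Miller, \emph{On relations between Adams spectral sequences, with an application to the stable homotopy of a Moore space}, J. Pure Appl. Algebra 20 (1981).
\bibitem[OAI]{OAI} OpenAI, \emph{The Kervaire invariant problem at the prime three}, preprint, github.com/openai/math, 2026.
\bibitem[Pst]{Pst} P. Pstragowski, \emph{Synthetic spectra and the cellular motivic category}, Invent. Math. 232 (2023).
\bibitem[PV]{PV} P. Pstragowski and P. VanKoughnett, \emph{Abstract Goerss--Hopkins theory}, Adv. Math. 395 (2022).
\bibitem[Rav78]{Rav78} D. Ravenel, \emph{The non-existence of odd primary Arf invariant elements in stable homotopy}, Math. Proc. Cambridge Philos. Soc. 83 (1978).
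\bibitem[Rav98]{Rav98} D. Ravenel, \emph{What we still don't know about loop spaces of spheres}, Contemp. Math. 220 (1998).
\bibitem[RW]{RW} D. Ravenel and W. S. Wilson, \emph{The Morava $K$-theories of Eilenberg--MacLane spaces and the Conner--Floyd conjecture}, Amer. J. Math. 102 (1980).
\bibitem[Tam]{Tamaki} D. Tamaki, \emph{The fiber of iterated Freudenthal suspension and Morava $K$-theory of $\Omega^kS^{2\ell+1}$}, Contemp. Math. 293 (2002).
\bibitem[Tod]{Toda} H. Toda, \emph{Extended $p$-th powers of complexes and applications to homotopy theory}, Proc. Japan Acad. 44 (1968).
\bibitem[Wil]{Wilson} W. S. Wilson, \emph{Brown--Peterson homology: an introduction and sampler}, CBMS Regional Conf. Ser. in Math. 48, 1982.
\end{thebibliography}

\end{document}
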